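\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\spd}{spd}
\DeclareMathOperator{\gldim}{gldim}
\DeclareMathOperator{\Kdim}{Kdim}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title{Simple modules do not determine the global dimension\\ of a Noetherian ring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k$ be any field. We construct a simple $k$-algebra $R$, a left and right Noetherian domain, whose simple left and right modules all have projective dimension at most $2$ and whose global dimension is infinite. This gives a negative answer to the question whether the global dimension of a Noetherian ring can be computed from its simple modules. The ring $R$ has Krull dimension $2$ and finite injective dimension on both sides. It is a union of quantum spheres over division rings, embedded in one another in such a way that every infinite dimensional simple module eventually ceases to be simple.
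\end{abstract}

\noindent{\it Keywords:} Global dimension, Noetherian ring, simple module, critical module, skew polynomial ring.
\medskip

\noindent{2020 {\it Mathematics Subject Classification.} 16E10, 16P40, 16D30, 16S36}

\section{Introduction}\label{intro}

\subsection{Motivating context}\label{context}
For a ring $A$, let $\spd(A)$ be the supremum of the projective dimensions of the simple right $A$-modules. Throughout, ``Noetherian'' means left and right Noetherian. It is classical that $\spd(A)$ is the global dimension of $A$ when $A$ is commutative Noetherian, or Artinian \cite{Aus}. For noncommutative Noetherian rings the main general results are these.

\begin{theorem}\label{known}
Let $A$ be a Noetherian ring. Then $\gldim(A)=\spd(A)$ in each of the following cases.
\begin{enumerate}
\item[(1)] {\rm(Bhatwadekar \cite{Bhat}, Goodearl \cite{Good}; see \cite[\S7.1]{McCR})} $\gldim(A)$ is finite.
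\item[(2)] {\rm(Rainwater \cite{Rain})} $A$ is fully bounded.
\end{enumerate}
\end{theorem}

The equality can fail for rings which are Noetherian on one side only \cite{Fields}. The two-sided case is one of the test problems for Noetherian rings in \cite[Appendix]{GW}:

\begin{question}\label{problem}
Is $\gldim(A)=\spd(A)$ for every Noetherian ring $A$?
\end{question}

By Theorem \ref{known}(1), this asks whether a bound on the projective dimensions of the simple modules forces the global dimension to be finite. We show that it does not.

\subsection{Simple versus critical modules}\label{idea}
The construction has a parallel in the work of Brown, Carvalho and Matczuk \cite{BCM} on skew polynomial rings over a discrete valuation ring with uniformiser $X$. They study a cyclic torsion module by reducing it modulo the normal element $X$ and by localising to a principal ideal domain. Using a criterion of Bavula and Van Oystaeyen \cite{BVO}, they find two kinds of faithful module with an irreducible relator $z$, \cite[Theorem 1.2 and \S5.4]{BCM}. If $z$ is a unit modulo $X$ (their type {\bf(B)}), the module is simple and infinite dimensional. Otherwise (type {\bf(C)}) it is $1$-critical, and all its simple subfactors are finite dimensional.

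In these terms, we hide infinite projective dimension in modules of type {\bf(C)}. For this to be of use the modules of type {\bf(B)} must be removed, and inverting their relators would remove the singularity as well. We instead \emph{convert} type {\bf(B)} into type {\bf(C)}, by enlarging the ring of coefficients while moving $X$.

\subsection{Twists}\label{twistintro}
Let $q$ be a non-zero element of a field $k$, not a root of unity. For a division $k$-algebra $D$, let $S_D$ be the ring generated over $D$ by elements $X,\theta,\eta$ which commute with $D$ and satisfy
\begin{equation}\label{rels}
\theta X=qX\theta,\qquad \eta X=q^{-1}X\eta,\qquad \eta\theta=(X-1)^2,\qquad \theta\eta=(qX-1)^2 .
\end{equation}
This is a generalised Weyl algebra. The repeated root gives it infinite global dimension, a phenomenon known from \cite{Staff,Hodges,Bav}. In \S\ref{twists} we define embeddings $S_D\to S_E$, for suitable division rings $E\supset D$, which we call \emph{twists}. They extend scalars on the left and on the right, but the image of $X$ is no longer normal. Iterating them yields the following result, proved in \S\ref{ring}.

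\begin{theorem}\label{tower}
There are division $k$-algebras $k=D_0\subset D_1\subset\cdots$, with union $\Delta$, and twists $S_{D_n}\to S_{D_{n+1}}$, whose direct limit $R$ has the following properties.
\begin{enumerate}
\item[(1)] $R$ is a simple Noetherian domain of left and right Krull dimension at most $2$.
\item[(2)] Every simple left or right $R$-module is finite dimensional over $\Delta$.
\end{enumerate}
\end{theorem}

Several ingredients have a history. The algebra $S_k$ is one of the quantum spheres of Podle\'s \cite{Pod}, and the formulas for the twists are modelled on the coactions of the two Borel subgroups of quantum $SL_2$. That tensoring with a large division ring creates new finite dimensional modules is familiar from, for example, \cite{Resco}. We prove the Noetherian property from a chain condition on Hilbert functions, a consequence of Macaulay's theorem for which see also \cite{AP}.

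\subsection{The global dimension of $R$}\label{mainintro}
In \S\ref{global} we show that one right ideal of infinite projective dimension survives all the twists. This answers Question \ref{problem}.

\begin{theorem}\label{main}
Over every field there is an algebra $R$ with the following properties.
\begin{enumerate}
\item[(1)] $R$ is a simple Noetherian domain of left and right Krull dimension $2$.
\item[(2)] Every simple left or right $R$-module has projective dimension at most $2$.
\item[(3)] The modules $R_R$ and ${}_RR$, and all simple left or right $R$-modules, have injective dimension at most $2$.
\item[(4)] $\gldim(R)=\infty$.
\end{enumerate}
\end{theorem}

Among prime rings the number $2$ cannot be lowered in (1) or in (2); see Proposition \ref{sharp}. By (3), the example is of a different nature from Shaul's recent Noetherian ring with finite injective dimension on one side only \cite{Shaul}.

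\section{Background results and notation}\label{background}

\subsection{Flat extensions}\label{flat}
We use without comment the basic facts on Ore localisation and on Krull and homological dimensions in \cite[Chapters 2, 6 and 7]{McCR}. In particular, flat and projective dimension agree for finitely generated modules over a Noetherian ring. The next lemma follows on tensoring a resolution by finitely generated projective modules.

\begin{lemma}\label{base}
Let $A$ be a Noetherian subring of a ring $B$, with $B$ flat as a left and as a right $A$-module. Let $M$ be a finitely generated right $A$-module. Then $\pd_B(M\otimes_AB)\leq\pd_A(M)$, and for all $i$,
$$\Ext^i_B(M\otimes_AB,B)\;\cong\;B\otimes_A\Ext^i_A(M,A).$$
\end{lemma}

\subsection{Macaulay's theorem}

\begin{theorem}[\cite{Mac}; see {\cite[\S6.3]{HH}}]\label{macaulay}
Let $\mathfrak a$ be a homogeneous ideal of the commutative polynomial ring $k[x,y,z]$. In each degree $m$, take the $\dim_k\mathfrak a_m$ lexicographically largest monomials. Then these monomials span an ideal $\mathfrak a^{\rm lex}$.
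\end{theorem}

Thus $\mathfrak a^{\rm lex}$ depends only on the Hilbert function of $\mathfrak a$. Moreover, if $\dim_k\mathfrak a_m\leq\dim_k\mathfrak b_m$ for all $m$, then $\mathfrak a^{\rm lex}\subseteq\mathfrak b^{\rm lex}$.

\subsection{Notation}\label{notation}
Modules are right modules unless we say otherwise. We fix $k$ and $q$ as in \S\ref{twistintro}, and $D$ always denotes a division ring with $k$ in its centre. Put
$$L_D\;:=\;D[X][\theta^{\pm1};\alpha],\qquad \alpha|_D=\mathrm{id},\quad\alpha(X)=qX .$$
The relations (\ref{rels}) hold in $L_D$ with $\eta=(X-1)^2\theta^{-1}$. They show that $S_D$ is spanned over $D$ by the \emph{standard monomials}
$$X^i\theta^j\quad(i,j\geq0),\qquad\qquad X^i\eta^j\quad(i\geq0,\ j\geq1).$$
These are linearly independent in $L_D$. So they form a basis of $S_D$, and we regard $S_D$ as a subring of the domain $L_D$. The element $X$ is normal in both rings, and
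\begin{equation}\label{modX}
S_D/XS_D\;=\;L_D/XL_D\;=\;D[\theta^{\pm1}],
\end{equation}
a Laurent polynomial ring in a central variable.

The set of relations (\ref{rels}) is unchanged by the substitution
\begin{equation}\label{symm}
(q,\,X,\,\theta,\,\eta)\;\longmapsto\;(q^{-1},\,qX,\,\eta,\,\theta).
\end{equation}
Hence every statement about $\theta$, proved for all $q$, has a counterpart for $\eta$.

We use two gradings of $L_D$: the monomial $X^i\theta^j$ has \emph{weight} $j$ and \emph{degree} $i+j$. The subring $S_D$ is graded by weight, with components $D[X]\theta^j$ and $D[X]\eta^j$ of weights $j$ and $-j$. It is not graded by degree, since
\begin{equation}\label{eta}
\eta\;=\;\theta^{-1}-2X\theta^{-1}+X^2\theta^{-1}
\end{equation}
has components of degrees $-1$, $0$ and $1$.

Let $F_m=F_mS_D$ be the $D$-span of the standard monomials with $i+j\leq m$, and put $F_{-1}=0$. The components of highest degree of the standard monomials are scalar multiples of distinct monomials of $L_D$. Therefore $\{F_m\}$ is the filtration induced by degree, and $\gr S_D$ is isomorphic to the subring of $L_D$ generated by $D$, $X$, $\theta$ and $X^2\theta^{-1}$. Thus
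\begin{equation}\label{grdomain}
\gr S_D\textit{ is a domain, and }\dim_D(F_m/F_{m-1})=2m+1.
\end{equation}
Also, $\gr S_D$ is a graded factor of an iterated skew polynomial ring $P_D$ in three variables of degree $1$, which commute with $D$ and commute with each other up to powers of $q$. In particular $S_D$ is Noetherian. The \emph{Hilbert function} of a right ideal $I$ of $S_D$ is
$$h_I(m)\;:=\;\dim_D\;F_m/\bigl(F_{m-1}+(I\cap F_m)\bigr),$$
the dimension being taken on the right.

\section{Modules over $S_D$}\label{modules}

\subsection{Two localisations}

\begin{lemma}\label{cover}
\begin{enumerate}
\item[(1)] The powers of $\theta$ form a left and right Ore set in $S_D$, and so do the powers of $\eta$. Both localisations have global dimension at most $2$.
\item[(2)] For $n\geq1$, the elements $\eta^n\theta^n$ and $\theta^n\eta^n$ are coprime polynomials in $k[X]$. Hence no non-zero left or right $S_D$-module is both $\theta$-torsion and $\eta$-torsion.
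\item[(3)] On each simple $S_D$-module, at least one of $\theta$ and $\eta$ acts injectively.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $a\in L_D$, then $a\theta^n$ and $\theta^na$ lie in $S_D$ for large $n$. So $L_D$ is the left and right localisation of $S_D$ at the powers of $\theta$. Its global dimension is at most $2$ by \cite[Theorem 7.5.3]{McCR}. For $\eta$, use (\ref{symm}).

(2) By (\ref{rels}) and induction,
$$\eta^n\theta^n=\prod_{i=0}^{n-1}(q^{-i}X-1)^2,\qquad\qquad\theta^n\eta^n=\prod_{i=1}^{n}(q^{i}X-1)^2 .$$
These have no common root, as $q$ is not a root of unity. An element of a module which is killed by $\theta^n$ and by $\eta^n$ is killed by both polynomials, and so is zero.

(3) By (1), the $\theta$-torsion elements form a submodule, as do the $\eta$-torsion elements. By (2), one of these submodules is proper.
\end{proof}

\begin{proposition}\label{regular}
\begin{enumerate}
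\item[(1)] If $V$ is a simple $S_D$-module with $\dim_DV<\infty$, then $\pd(V)\leq2$.
\item[(2)] If $M$ is a finitely generated $S_D$-module, then $\Ext^i_{S_D}(M,S_D)=0$ for all $i>2$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Lemma \ref{cover}(3) and (\ref{symm}) we may assume that $\theta$ acts injectively on $V$. This action is $D$-linear, hence bijective, so $V$ is an $L_D$-module. A projective resolution of $V$ over $L_D$ is a flat resolution over $S_D$. Thus $V$ has flat, and so projective, dimension at most $2$.

(2) By Lemmas \ref{base} and \ref{cover}(1), the left module $\Ext^i_{S_D}(M,S_D)$ is both $\theta$-torsion and $\eta$-torsion when $i>2$. Now apply Lemma \ref{cover}(2).
\end{proof}

\subsection{A periodic right ideal}
Define the right ideals
$$J_D\;:=\;\eta S_D+(X-1)S_D,\qquad\qquad K_D\;:=\;\theta S_D+(qX-1)S_D .$$
They are graded by weight, and they are interchanged by (\ref{symm}). The following calculation is of the kind standard for generalised Weyl algebras with a repeated root, \cite{Staff,Hodges,Bav}.

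\begin{proposition}\label{periodic}
The modules $J_D$ and $K_D$ are isomorphic, and there is a non-split exact sequence
\begin{equation}\label{seq}
0\longrightarrow K_D\longrightarrow S_D\oplus S_D\longrightarrow J_D\longrightarrow0 .
\end{equation}
In particular, $J_D$ is not projective.
\end{proposition}

\begin{proof}
Put $c:=(X-1)\theta^{-1}\in L_D$. Then
\begin{equation}\label{cids}
c\theta=X-1,\qquad c(qX-1)=\eta=(X-1)c,\qquad\theta c=qX-1 .
\end{equation}
Hence $cK_D=J_D$, which gives the isomorphism.

Map $S_D\oplus S_D$ onto $J_D$ by $(a,b)\mapsto\eta a-(X-1)b$. By (\ref{cids}), the kernel consists of the pairs $(a,ca)$ with $a\in S_D$ and $ca\in S_D$. To obtain (\ref{seq}) we must show that
\begin{equation}\label{colon}
\{a\in S_D:ca\in S_D\}\;=\;K_D .
\end{equation}
We know that $cK_D\subseteq S_D$, and clearly $S_D=K_D+\sum_{j\geq0}D\eta^j$. The element $c\eta^j$ has weight $-j-1$, and $(X-1)c\eta^j=\eta^{j+1}$. So $c\eta^j$ does not lie in $D[X]\eta^{j+1}$, which is the component of $S_D$ of that weight. As these weights are distinct, (\ref{colon}) follows.

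Suppose that (\ref{seq}) splits. A retraction onto $K_D$ has the form $(a,b)\mapsto r_1a+r_2b$ with $r_1,r_2\in K_D$. Then $(r_1+r_2c)a=a$ for all $a\in K_D$, and so
\begin{equation}\label{one}
r_1+r_2c\;=\;1
\end{equation}
in $L_D$. The weight $0$ component of $r_1$ lies in $\theta D[X]\eta+(qX-1)D[X]=(qX-1)D[X]$. That of $r_2c$ lies in $D[X]\theta c=(qX-1)D[X]$. This contradicts (\ref{one}).
\end{proof}

\subsection{A test for finite dimensionality}

\begin{definition}\label{form}
A \emph{$\theta$-form} over $D$ is a non-zero element $\sum_{i=0}^dc_iX^{d-i}\theta^i$ of $S_D$, where $d\geq0$ and $c_i\in D$. An \emph{$\eta$-form} is a non-zero element $\sum_{i=0}^dc_iX^{d-i}\eta^i$.
\end{definition}

The substitution (\ref{symm}) interchanges the two kinds of form.

\begin{lemma}\label{finite}
Let $I$ be a maximal right ideal of $S_D$, and put $V=S_D/I$. Then $\dim_DV<\infty$ in each of the following cases:
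\begin{enumerate}
\item[(1)] $X\in I$;
\item[(2)] $I$ contains a $\theta$-form and an $\eta$-form.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (\ref{modX}), $V$ is a proper cyclic factor of $D[\theta^{\pm1}]$.

(2) By (1) we may assume that $VX\neq0$. As $X$ is normal, it then acts injectively on $V$. By Lemma \ref{cover}(3) and (\ref{symm}) we may assume that $\theta$ also acts injectively. So $V$ embeds in its localisation $vA$, where $v=1+I$ and $A:=L_D[X^{-1}]$. Grade $A$ by degree. With $Y:=X\theta^{-1}$ we have
$$A_0=D[Y^{\pm1}],\qquad\qquad A_j=A_0\theta^j .$$

If $a\in I$ is a $\theta$-form of degree $d$, then $a\theta^{-d}$ is a non-zero element of $A_0$ which kills $v$. Hence $r:=\dim_D(vA_0)$ is finite. Since $\theta$ acts $D$-linearly and bijectively on $vA$,
\begin{equation}\label{layers}
\dim_D(vA_j)=r\quad\textit{for all }j\in\mathbb Z .
\end{equation}

Now let $b=\sum_{i=0}^{e}c_iX^{f-i}\eta^i\in I$ be an $\eta$-form, with $c_e\neq0$. By (\ref{eta}), the component of lowest degree of $X^{f-i}\eta^i$ is $X^{f-i}\theta^{-i}$, of degree $f-2i$. So the component of lowest degree of $b$ is $c_eX^{f-e}\theta^{-e}$, a unit of $A$. Multiplying $b$ on the right by the inverse of this unit, we find that $v$ is killed by an element $1+b_1+\cdots+b_n$ with $b_i\in A_i$. Therefore
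$$vA_j\;\subseteq\;vA_{j+1}+\cdots+vA_{j+n}\quad\textit{for all }j\in\mathbb Z .$$
Given $\ell\in\mathbb Z$, downward induction on $j$ now shows that
$$\sum_{j\leq\ell}vA_j\;\subseteq\;vA_{\ell+1}+\cdots+vA_{\ell+n}.$$
By (\ref{layers}), the right side has dimension at most $nr$, whatever the value of $\ell$. Hence $\dim_D(vA)\leq nr$.
\end{proof}

\section{Twists}\label{twists}

\subsection{Definition and first properties}\label{deftwist}
Adjoin to $D$ two variables $u,w$ which commute with $D$ and satisfy $uw=qwu$. The resulting skew polynomial ring is a Noetherian domain; let $D^+$ be its quotient division ring. In $L_{D^+}$ the element $u\theta$ is a unit, and
$$(u\theta)(X+w\theta)\;=\;q(X+w\theta)(u\theta).$$
So there is a homomorphism $\iota^+:L_D\to L_{D^+}$ which is the identity on $D$, with
\begin{equation}\label{plus}
\iota^+(\theta)=u\theta,\qquad\qquad\iota^+(X)=X+w\theta .
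\end{equation}
Expanding $\iota^+(\eta)=(X-1+w\theta)^2\theta^{-1}u^{-1}$ gives
\begin{equation}\label{pluseta}
\iota^+(\eta)\;=\;\bigl(\eta+w((1+q)X-2)+w^2\theta\bigr)u^{-1}.
\end{equation}
Thus $\iota^+$ restricts to a homomorphism $S_D\to S_{D^+}$, the \emph{twist along $\theta$}.

Applying (\ref{symm}) and rescaling $w$, we obtain the \emph{twist along $\eta$}. This is a homomorphism $\iota^-:S_D\to S_{D^-}$, where $D^-$ is defined with the relation $uw=q^{-1}wu$, and
\begin{equation}\label{minus}
\iota^-(\eta)=u\eta,\qquad\qquad\iota^-(X)=X+w\eta .
\end{equation}
Since $\eta\theta=(X-1)^2$ and the target rings are domains, the twists are determined by (\ref{plus}) and (\ref{minus}) respectively.

\begin{lemma}\label{free}
Let $\iota:S_D\to S_E$ be either twist.
\begin{enumerate}
\item[(1)] The maps $a\otimes e\mapsto\iota(a)e$ and $e\otimes a\mapsto e\iota(a)$ give bijections
$$F_mS_D\otimes_DE\longrightarrow F_mS_E,\qquad\qquad E\otimes_DF_mS_D\longrightarrow F_mS_E$$
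for every $m$. Hence $\iota$ is injective, and $S_E$ is free as a left and as a right $\iota(S_D)$-module.
\item[(2)] Let $I$ be a right ideal of $S_D$, and put $I'=\iota(I)S_E$. Then $\iota^{-1}(I')=I$ and $h_{I'}=h_I$. Moreover $S_E/I'\cong(S_D/I)\otimes_DE$ as right $E$-spaces.
\item[(3)] $J_D\otimes_{S_D}S_E\cong J_E$, the tensor product being formed using $\iota$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{symm}) we may take $\iota=\iota^+$; for (3) we also use here that $J_D\cong K_D$.

(1) Let $b\in F_m$ be a standard monomial of weight $j$. By (\ref{plus}) and (\ref{pluseta}), $\iota(b)\in F_mS_E$ and
$$\iota(b)\;=\;u^jb+(\textit{terms of weight greater than }j).$$
Order the finitely many standard monomials in $F_m$ by weight. The matrix over $E$ expressing their images in terms of them is triangular, with non-zero diagonal entries. The standard monomials commute with $E$, so their images form both a left and a right $E$-basis of $F_mS_E$.

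(2) Identify $S_E$ with $S_D\otimes_DE$ by (1). Then $I'=I\otimes_DE$, and $I'\cap F_mS_E=(I\cap F_mS_D)\otimes_DE$. All three assertions follow.

(3) By flatness and (\ref{plus}),
$$K_D\otimes_{S_D}S_E\;\cong\;\iota(K_D)S_E\;=\;\theta uS_E+(qX-1+\theta qw)S_E\;=\;K_E .$$
Now use Proposition \ref{periodic}.
\end{proof}

\subsection{Reduction modulo $X$}
For a maximal right ideal $I$ of $S_D$, the condition $I+XS_D=S_D$ is the analogue of type {\bf(B)} in \cite{BCM}. The next result says exactly when this condition holds after a twist.

\begin{proposition}\label{convert}
Let $I$ be a right ideal of $S_D$.
\begin{enumerate}
\item[(1)] $\iota^+(I)S_{D^+}+XS_{D^+}=S_{D^+}$ if and only if $I$ contains a $\theta$-form.
\item[(2)] $\iota^-(I)S_{D^-}+XS_{D^-}=S_{D^-}$ if and only if $I$ contains an $\eta$-form.
\end{enumerate}
\end{proposition}

\begin{proof}
By (\ref{symm}) it suffices to prove (1). Write $E=D^+$, and let $\varphi:L_D\to E[\theta^{\pm1}]$ be $\iota^+$ followed by reduction modulo $X$. By (\ref{modX}), the equality in (1) is equivalent to
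\begin{equation}\label{unitideal}
\varphi(I)E[\theta^{\pm1}]\;=\;E[\theta^{\pm1}].
\end{equation}

With $Y=X\theta^{-1}$ we have $L_D=D[Y][\theta^{\pm1};\beta]$, where $\beta$ fixes $D$ and $\beta(Y)=qY$. Inverting the non-zero elements of $D[Y]$ gives the principal ideal domain
$$T\;:=\;D(Y)[\theta^{\pm1};\beta].$$
Now $\varphi(\theta)=u\theta$ and $\varphi(Y)=wu^{-1}$. The powers of $wu^{-1}$ are linearly independent over $D$. So $\varphi$ embeds $D[Y]$ in the division ring $E$, and therefore extends to an embedding of $T$ in $E[\theta^{\pm1}]$. Since $E[\theta^{\pm1}]=\bigoplus_j(u\theta)^jE$, a left basis of $E$ over $\varphi(D(Y))$ is a left basis of $E[\theta^{\pm1}]$ over $\varphi(T)$. Hence
$$\textit{(\ref{unitideal}) holds if and only if }IT=T .$$

A $\theta$-form of degree $d$ is a non-zero element of $D[Y]\theta^d$, and so is a unit of $T$. Thus $IT=T$ if $I$ contains one. Conversely, suppose that $1=\sum_ia_it_i$ with $a_i\in I$ and $t_i\in T$. Choose a non-zero $p\in D[Y]$ with $t_ip\in L_D$ for all $i$. Then choose $n\geq\deg_Yp$ with $t_ip\theta^n\in S_D$ for all $i$. The element $p\theta^n=\sum_ia_i(t_ip\theta^n)$ lies in $I$, and it is a $\theta$-form.
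\end{proof}

\section{The ring $R$}\label{ring}

\subsection{Construction}\label{construct}
Put $D_0=k$. Let $D_{n+1}=D_n^+$ for $n$ even and $D_{n+1}=D_n^-$ for $n$ odd. Set $R_n:=S_{D_n}$. Embed $R_n$ in $R_{n+1}$ by $\iota^+$ for $n$ even and by $\iota^-$ for $n$ odd, and define
$$R\;=\;R(q)\;:=\;\bigcup_{n\geq0}R_n,\qquad\qquad\Delta\;:=\;\bigcup_{n\geq0}D_n .$$
Each $R_n$ has its own generators, which we now write as $X_n,\theta_n,\eta_n$. A $\theta$-form or $\eta$-form \emph{of $R_n$} is one in these generators.

The ring $R$ is a domain. By Lemma \ref{free} it is flat on both sides over each $R_n$, and
\begin{equation}\label{faithful}
IR\cap R_n=I,\qquad R/IR\cong(R_n/I)\otimes_{D_n}\Delta\ \textit{ as right }\Delta\textit{-spaces},
\end{equation}
for every right ideal $I$ of $R_n$.

\begin{lemma}\label{opposite}
$R(q)^{\rm op}\cong R(q^{-1})$.
\end{lemma}

\begin{proof}
The set of relations (\ref{rels}) is preserved if we reverse all products, fix $X$, and interchange $\theta$ and $\eta$. This identifies $(S_D)^{\rm op}$ with $S_{D^{\rm op}}$. Also $(D^{\pm})^{\rm op}=(D^{\rm op})^{\mp}$. By (\ref{plus}) and (\ref{minus}), these identifications turn $\iota^{\pm}$ into $\iota^{\mp}$. So $R(q)^{\rm op}$ is the limit of the alternating sequence of twists which starts with $\iota^-$. By (\ref{symm}) that limit is $R(q^{-1})$.
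\end{proof}

Since $q$ is arbitrary, we need only prove statements about $R$ on the right.

\subsection{Chain conditions and ideals}

\begin{proposition}\label{noeth}
$R$ is Noetherian. If $I$ is a non-zero right ideal of $R$, then $\Kdim(R/I)\leq1$. Hence $\Kdim(R)\leq2$.
\end{proposition}

\begin{proof}
First let $I$ be a right ideal of some $S_D$. The inverse image of $\gr I$ in $P_D$ is a graded right ideal. Its lexicographic leading monomials form a monomial ideal, because the variables of $P_D$ commute up to scalars. View this as an ideal $\mathfrak a$ of $k[x,y,z]$. By Gaussian elimination over $D$, exactly $h_I(m)$ monomials of degree $m$ lie outside $\mathfrak a$. By Theorem \ref{macaulay}, the ideal $\lambda(I):=\mathfrak a^{\rm lex}$ depends only on $h_I$. If $I\subsetneq I'$, then $\gr I\subsetneq\gr I'$, so that
\begin{equation}\label{strict}
h_{I'}\leq h_I,\qquad h_{I'}\neq h_I,\qquad\lambda(I)\subsetneq\lambda(I').
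\end{equation}

Now let $I$ be a finitely generated right ideal of $R$, with generators in $R_n$. By (\ref{faithful}), these elements generate $I\cap R_m$ for every $m\geq n$. By Lemma \ref{free}(2), the Hilbert function of $I\cap R_m$ is the same for all $m\geq n$. Call it $h_I$, and define $\lambda(I)$ accordingly. Any two finitely generated right ideals have generators in a common $R_n$, so (\ref{strict}) holds for finitely generated right ideals $I\subsetneq I'$ of $R$. As $k[x,y,z]$ is Noetherian, $R$ has the ascending chain condition on finitely generated right ideals. It is therefore right Noetherian.

Suppose that $I\neq0$. For large $n$, choose a non-zero element of $I\cap R_n$, of filtration degree $d$ say. By (\ref{grdomain}),
$$h_I(m)\;\leq\;(2m+1)-(2(m-d)+1)\;=\;2d\qquad(m\geq d).$$
Being the Hilbert function of $k[x,y,z]/\lambda(I)$, the function $h_I$ is eventually polynomial. So it is eventually a constant $e(I)$. If $I\subseteq I'\subseteq I''$ and $e(I')=e(I'')$, then by (\ref{strict}) the length of $I''/I'$ is at most the finite number $\sum_m(h_{I'}(m)-h_{I''}(m))$. Along a descending chain of right ideals containing $I$, the values of $e$ are non-decreasing and bounded by $e(I)$. Thus all but finitely many factors of the chain have finite length; that is, $\Kdim(R/I)\leq1$. The last assertion follows.
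\end{proof}

\begin{proposition}\label{simplering}
$R$ is a simple ring.
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{power}
\textit{every non-zero ideal }H\textit{ of }S_D\textit{ contains a power of }X.
\end{equation}
As $q$ is not a root of unity, the quantum torus $L_k[X^{-1}]$ is simple with centre $k$; see \cite[\S1.8]{McCR}. So $A=L_D[X^{-1}]=D\otimes_kL_k[X^{-1}]$ is simple. Since $A$ is an Ore localisation of the Noetherian ring $S_D$, the right ideal $HA$ is an ideal, and hence $HA=A$. Thus $X^i\theta^j\in H$ for some $i,j\geq1$. It follows that $H$ contains $X^i\theta^j\eta^j$ and $X^i\eta^j\theta^j$. By Lemma \ref{cover}(2), $X^i\in H$. This proves (\ref{power}).

Now let $H$ be a non-zero ideal of $R$, and choose an even $n$ with $H\cap R_n\neq0$. Put $H'=H\cap R_{n+1}$. By (\ref{power}) for $R_n$, the ideal $H'$ contains a power of $X_n=X_{n+1}+w\theta_{n+1}$. This element is a unit modulo $X_{n+1}R_{n+1}$, so $H'+X_{n+1}R_{n+1}=R_{n+1}$. By (\ref{power}) for $R_{n+1}$, the ideal $X_{n+1}R_{n+1}$ is nilpotent modulo $H'$. Hence $1\in H'$.
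\end{proof}

\subsection{Simple $R$-modules}
The following result completes the proof of Theorem \ref{tower}.

\begin{theorem}\label{simples}
Let $V$ be a simple $R$-module. Then $V\cong V_m\otimes_{R_m}R$ for some $m$ and some simple $R_m$-module $V_m$ of finite dimension over $D_m$. Consequently $\dim_\Delta V<\infty$ and $\pd_R(V)\leq2$.
\end{theorem}

\begin{proof}
Write $V=R/I$. By Proposition \ref{noeth}, $I$ has a finite set of generators in $R_n$ for some even $n$. For $m\geq n$, put $I_m:=I\cap R_m$ and $V_m:=R_m/I_m$. Then
$$I_{m+1}=I_mR_{m+1},\qquad I=I_mR,\qquad V\cong V_m\otimes_{R_m}R .$$
By (\ref{faithful}), a right ideal strictly between $I_m$ and $R_m$ would generate one strictly between $I$ and $R$. So each $I_m$ is a maximal right ideal.

If $X_m\in I_m$ for $m=n+1$ or for $m=n+2$, then $V_m$ is finite dimensional by Lemma \ref{finite}(1). Otherwise, by maximality,
\begin{align}
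I_nR_{n+1}+X_{n+1}R_{n+1}\;&=\;R_{n+1},\label{first}\\
I_{n+1}R_{n+2}+X_{n+2}R_{n+2}\;&=\;R_{n+2}.\label{second}
\end{align}
By (\ref{first}) and Proposition \ref{convert}(1), $I_n$ contains a $\theta$-form of $R_n$. The map $\iota^+$ is injective, so by (\ref{plus}) it takes $\theta$-forms to $\theta$-forms. Thus $I_{n+1}$ contains a $\theta$-form of $R_{n+1}$. By (\ref{second}) and Proposition \ref{convert}(2), $I_{n+1}$ also contains an $\eta$-form of $R_{n+1}$. Hence $V_{n+1}$ is finite dimensional by Lemma \ref{finite}(2).

Finally, $\dim_\Delta V<\infty$ by (\ref{faithful}), and $\pd_R(V)\leq2$ by Proposition \ref{regular}(1) and Lemma \ref{base}.
\end{proof}

\section{Global dimension via simple modules}\label{global}

\subsection{A right ideal of infinite projective dimension}

\begin{proposition}\label{infinite}
Let $N:=\eta_0R+(X_0-1)R$. There is an exact sequence
\begin{equation}\label{self}
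0\longrightarrow N\longrightarrow R\oplus R\longrightarrow N\longrightarrow0,
\end{equation}
and $\pd_R(N)=\infty$.
\end{proposition}

\begin{proof}
Write $J=J_k$ and $K=K_k$, so that $N=JR$. Tensoring (\ref{seq}) with the flat $R_0$-module $R$ gives the exact sequence
\begin{equation}\label{seqR}
0\longrightarrow KR\longrightarrow R\oplus R\longrightarrow JR\longrightarrow0 .
\end{equation}
Since $K\cong J$, we have $KR\cong JR$, which yields (\ref{self}).

Suppose that $\pd_R(N)=d<\infty$. If $d\geq1$, then (\ref{self}) gives $\pd_R(N)=d-1$. So $d=0$, and (\ref{seqR}) splits. A retraction $R\oplus R\to KR$ sends the two basis vectors into $KR_n$ for some $n$. It therefore restricts to a retraction for the exact sequence
$$0\longrightarrow KR_n\longrightarrow R_n\oplus R_n\longrightarrow JR_n\longrightarrow0 .$$
Thus $JR_n\cong J\otimes_{R_0}R_n$ is a projective $R_n$-module. But $n$ applications of Lemma \ref{free}(3) show that this module is isomorphic to $J_{D_n}$. This contradicts Proposition \ref{periodic}.
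\end{proof}

\subsection{Sharpness}
The following observation uses only standard arguments.

\begin{proposition}\label{sharp}
Let $A$ be a prime Noetherian ring with $\Kdim(A_A)\leq1$ or $\spd(A)\leq1$. Then $\gldim(A)=\spd(A)$.
\end{proposition}

\begin{proof}
If $\spd(A)=0$ then $A$ is semisimple, so assume that $\spd(A)\geq1$. We claim that
\begin{equation}\label{length}
A/I\textit{ has finite length for every essential right ideal }I.
\end{equation}
When $\Kdim(A_A)\leq1$, this holds because $I$ contains a regular element, \cite[Lemma 6.3.9]{McCR}.

Suppose that $\spd(A)=1$ and that (\ref{length}) fails for $I$. Then there is an infinite chain $A=I_0\supset I_1\supset\cdots$ of right ideals containing $I$, with simple factors. Each $A/I_j$ has projective dimension at most $1$, so each $I_j$ is projective, and hence reflexive. Write $M^*=\Hom_A(M,A)$. As $I_j/I$ is torsion, restriction embeds the $I_j^*$ as an ascending chain in the Noetherian left module $I^*$. So $I_j^*=I_{j+1}^*$ for some $j$. Dualising again gives $I_j=I_{j+1}$, a contradiction.

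By (\ref{length}), essential right ideals have projective dimension at most $\spd(A)-1$. Every right ideal is a direct summand of an essential one. Hence every cyclic module has projective dimension at most $\spd(A)$, and $\gldim(A)\leq\spd(A)$ by \cite{Aus}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
Given a field $k_0$, let $k=k_0(q)$ with $q$ transcendental, and let $R=R(q)$. By Lemma \ref{opposite} it is enough to argue on the right.

Statement (2) is part of Theorem \ref{simples}, and (4) follows from Proposition \ref{infinite}. By Propositions \ref{noeth} and \ref{simplering}, $R$ is a simple Noetherian domain with $\Kdim(R)\leq2$. Equality holds by (2), (4) and Proposition \ref{sharp}. This proves (1).

Every finitely generated $R$-module is finitely presented. So it has the form $M\otimes_{R_n}R$ for some $n$ and some finitely generated $R_n$-module $M$. By Lemma \ref{base} and Proposition \ref{regular}(2), $\Ext^3_R(M\otimes_{R_n}R,R)=0$. Hence $R_R$ has injective dimension at most $2$. The same bound then holds for every module with a finite resolution by finitely generated projective modules, and so for every simple module. This proves (3).
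\end{proof}

The final result records where the infinite global dimension is located, and shows that simple modules cannot be used to test projectivity either.

\begin{corollary}\label{critical}
\begin{enumerate}
\item[(1)] There is a cyclic $1$-critical $R$-module of infinite projective dimension, all of whose proper factors have projective dimension at most $2$.
\item[(2)] The non-projective right ideal $N$ of Proposition \ref{infinite} satisfies
$$\Ext^i_R(N,R)=\Ext^i_R(N,V)=\Tor_i^R(N,W)=0$$
for all $i\geq1$, all simple right modules $V$ and all simple left modules $W$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The module $R/N$ has infinite projective dimension and Krull dimension at most $1$. It is Noetherian, and each of its non-zero factors contains a cyclic critical submodule. So it has a finite series with cyclic critical factors, one of which has infinite projective dimension. That factor is not simple, by Theorem \ref{simples}, and is therefore $1$-critical. Its proper factors have finite length, so Theorem \ref{simples} bounds their projective dimensions.

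(2) By (\ref{self}), each of these groups is independent of $i\geq1$. They vanish for $i=3$ by Theorem \ref{main}(2) and (3).
\end{proof}

\begin{remark}
The algebra $R$ is a strictly increasing union of subalgebras, so it is not finitely generated. The construction says nothing about Question \ref{problem} for Noetherian algebras which are finitely generated over a field.
\end{remark}

\end{document}
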